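\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill $\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cof}{\operatorname{cof}}

\begin{document}

\begin{center}
{\Large\textit{Smooth Local Solvability of Monge-Amp\`ere Equations\\[2pt]
in the Plane Is Not a Borel Property}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\textsc{Abstract.} We show that the smooth metrics on a surface which have a smooth local isometric embedding into $\R^3$ form a complete analytic set. Consequently the local embedding problem has no Borel criterion of solvability. The same holds for the equations which prescribe the Hessian determinant and the Gaussian curvature of a graph. We also construct a smooth metric on a square which has isometric immersions of class $C^k$ for every finite $k$, but no smooth one near its center.
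\end{quote}

\section{Introduction}

We study three Monge-Amp\`ere equations in two variables:
\begin{align}
\det D^2z&=f(x,y),\label{MA}\\
\det D^2z&=f(x,y)(1+|\nabla z|^2)^2,\label{GC}\\
\det\nabla_g^2z&=K(\det g)(1-|\nabla_gz|^2),\qquad |\nabla_gz|<1.\label{DA}
\end{align}
The second prescribes the Gaussian curvature of a graph. The third is Darboux's equation for a metric $g$ of curvature $K$, and says that $g-dz^2$ is flat. Thus on a simply connected domain a solution of class $C^k$, $3\le k\le\infty$, is a coordinate function of a $C^k$ isometric immersion into $\R^3$. Conversely, the height of an isometric immersion over a tangent plane is a local solution. The basic problem is to say which smooth data $f$ or $g$ admit a smooth solution near a given point. For linear equations of principal type, Lewy's example \cite{Le} led eventually to a complete answer, the condition of Nirenberg and Treves (see \cite{Den}). We will show that no answer of this kind is possible for (\ref{MA})--(\ref{DA}).

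Many sufficient conditions are known. Analytic data, and data with $f$ or $K$ nonzero, are classical. Lin treated nonnegative curvature \cite{L1} and curvature with nonzero gradient \cite{L2}, and further types of vanishing are covered in \cite{HHL,HK}. Several of these theorems give a $C^k$ solution for each finite $k$, on a neighborhood depending on $k$. In the other direction, Nadirashvili and Yuan \cite{NY} proposed counterexamples for (\ref{DA}), and Khuri \cite{Kh} constructed smooth Monge-Amp\`ere equations, with lower order terms depending on $z$ and $\nabla z$, which have no local $C^3$ solution. Recently OpenAI \cite{O} produced a smooth metric with no smooth local isometric immersion, and Luo and Wang \cite{LW} produced one with none of class $C^2$. What remains is to describe the solvable data.

We give the spaces of smooth functions and smooth metrics on $\R^2$ their usual Polish topologies. A subset of a Polish space is \emph{analytic} if it is the projection of a Borel set in a product of Polish spaces. It is \emph{complete analytic} if, in addition, every analytic subset of $\mathbb N^{\mathbb N}$ is its preimage under a continuous map. Such a set is not Borel, and its complement is not analytic \cite{Ke}.\medskip

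\textit{\textbf{Theorem 1.} The set of smooth metrics on $\R^2$ for which some neighborhood of the origin has a smooth isometric embedding into $\R^3$ is complete analytic. So is the set of $f\in C^\infty(\R^2)$ for which \textup{(\ref{MA})} has a smooth solution near the origin, and so is the corresponding set for \textup{(\ref{GC})}.}\medskip

Therefore solvability is not equivalent to any condition built by countably many operations from inequalities on the data and their derivatives. Nor is it equivalent to the absence of an obstruction, whether a curve, a sequence of test functions or a solution of an auxiliary equation, as long as being an obstruction is a Borel condition. By contrast, the Arzel\`a-Ascoli theorem shows that having a local $C^k$ solution for every finite $k$ is a Borel property. Hence that property cannot imply smooth solvability. In fact it fails to do so even when the domain is independent of $k$. Let $Q=[-\frac12,\frac12]^2$.\medskip

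\textit{\textbf{Theorem 2.} There is a smooth metric on $\R^2$ for which $Q$ has a $C^k$ isometric immersion into $\R^3$ for every finite $k$, while no neighborhood of the origin has a smooth one. For each of \textup{(\ref{MA})} and \textup{(\ref{GC})} there is a smooth $f$ with the analogous property.}\medskip

These theorems require more than a counterexample, since we must keep a prescribed family of solutions while destroying all the others. We do this by solving the equation simultaneously for finitely many functions with different characteristic directions. The resulting system is underdetermined elliptic, however the curvature vanishes. Compactly supported solutions of such systems are familiar from gluing constructions \cite{Co,Del}, and our use of the Nullstellensatz goes back to Smith \cite{Sm}. To destroy solutions we follow Luo and Wang \cite{LW}, whose work succeeds \cite{O}. From them we take the use of a disc of negative curvature surrounded by positive curvature, the curved coordinates and the weight in \S2, and the idea of integrating along a characteristic. All the estimates needed are proved here. The arrangement of patches converging to a point is as in \cite{NY,Kh}. A model for the form of Theorem 1 is the theorem of Foreman, Rudolph and Weiss \cite{FRW} in ergodic theory.

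We now give the construction, up to a proposition about a single patch. Fix one of the three equations, and take $f=-\Delta\rho$ or $g=e^{2\rho}(dx^2+dy^2)$. The equation becomes
\begin{equation}
F(\rho,z):=\det H+E\,\Delta\rho=0,\qquad E>0.\label{F}
\end{equation}
For (\ref{MA}) and (\ref{GC}) we have $H=D^2z$, with $E=1$ and $E=(1+|\nabla z|^2)^2$ respectively. For (\ref{DA}),
\[
H=D^2z-d\rho\otimes dz-dz\otimes d\rho+(\nabla\rho\cdot\nabla z)I,\qquad E=e^{2\rho}-|\nabla z|^2 .
\]
When $\rho=0$ there are explicit solutions. Given functions $a(p),b(p)$, and $x$ such that $|a''|+|xb''|\le\frac12$, put
\[
Z[a,b](x,y)=\max_{p\in\R}\big(py-\tfrac12p^2+a(p)+xb(p)\big).
\]
The maximum is attained at $p$ exactly on the line $y=p-a'(p)-xb'(p)$, which we call a ruling. There
\begin{equation}
\nabla Z=(b(p),p),\qquad D^2Z=\frac{(b',1)\otimes(b',1)}{1-a''-xb''}.\label{flat}
\end{equation}
Thus $\det D^2Z=0$, and $Z\in C^k$ if $a,b\in C^k$, $k\ge2$. Changing $a,b$ within an interval changes $Z$ only on the corresponding rulings. If $\|a\|_{C^2},\|b\|_{C^2}\le\frac1{10}$, then $|\nabla Z|^2<\frac12$ on $Q$.\medskip

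\textit{\textbf{Proposition.} Let $q=(0,y_0)$ with $|y_0|\le\frac14$. Let $b_1,\dots,b_N\in C^\infty(\R)$ satisfy $\|b_i\|_{C^2}\le\frac1{20}$, assume that the numbers $m_i=b_i'(y_0)$ are distinct, and put $Z_i=Z[0,b_i]$. Given $n\ge1$ and $0<\delta<\frac1{10}$, there are a point $o\in B_\delta(q)$ and a function $\rho\in C_c^\infty(B_\delta(q))$ with $\|\rho\|_{C^n}<\delta$ which have the following properties.}

\textit{\textup{(a)} For each $i$ there is a smooth solution $z_i$ of \textup{(\ref{F})} on $Q$ such that $\|z_i-Z_i\|_{C^n}<\delta$, and $z_i-Z_i$ is supported in the strip $\{|\partial_yZ_i-y_0|<2\delta\}$.}

\textit{\textup{(b)} If $z$ is a smooth solution of \textup{(\ref{F})} on $B_\delta(q)$ with $\|z\|_{C^8}\le n$ and $E\ge1/n$, then for some $i$ we have, at the point $o$,}
\begin{equation}
H_{yy}^2>E/4,\qquad |H_{xy}/H_{yy}-m_i|<\delta.\label{menu}
\end{equation}

Note that the strip in (a) contains $B_\delta(q)$.

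A \emph{tree} is a nonempty set $\cT$ of finite sequences of nonnegative integers which is closed under taking initial segments. A \emph{branch} is an infinite sequence whose initial segments all lie in $\cT$. Trees form a compact space in the product topology, and those having a branch form a complete analytic set \cite[Theorem 27.1]{Ke}. We shall define a continuous map $\cT\mapsto\rho_\cT\in C^\infty(\R^2)$ such that, for $\rho=\rho_\cT$:
\begin{itemize}
\item[(i)] if $\cT$ has a branch, then (\ref{F}) has a smooth solution on $Q$;
\item[(ii)] if $\cT$ has an element of length $l$, then (\ref{F}) has a $C^{l+3}$ solution on $Q$;
\item[(iii)] if (\ref{F}) has a smooth solution near the origin, then $\cT$ has a branch.
\end{itemize}
The sets in Theorem 1 are analytic, because the pairs consisting of a datum and a smooth solution on $B_{1/j}$ form a Borel set for each $j$. So (i) and (iii) prove Theorem 1. Theorem 2 follows from (ii) and (iii), on taking a tree with arbitrarily long elements and no branch, such as the tree of strictly decreasing sequences.

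Let $y_n=10^{-6n}$ and $\delta_n=y_n^{n+1}$. Let $S_n$ be the finite set of sequences whose length and entries are at most $n$. For $\theta=(\theta_1,\dots,\theta_l)$ and $p>0$ put
\[
b_\theta(p)=\sum_{j=1}^l\theta_jp^{j+3}+p^{l+7/2}.
\]
For $\theta\in S_n$, the number $2b'_\theta(y_n)$ is a polynomial in $y_n^{1/2}=10^{-3n}$ whose coefficients are integers in $[0,10^{3n})$ and determine $\theta$. These numbers are therefore distinct.

Fix a smooth function $0\le\kappa\le1$, equal to $1$ for $p\le2$ and to $0$ for $p\ge3$, with $|\kappa'|,|\kappa''|\le10$. Put $\chi_n(p)=\kappa(p/y_n)-\kappa(p/y_{n+1})$. Then $\chi_n=1$ on $[3y_{n+1},2y_n]$, $\sum\chi_n=1$ on $(0,2y_1]$, and $|\chi_n^{(j)}|\le C_jp^{-j}$. For $\theta\in S_n$ the function $\chi_nb_\theta$ has $C^2$ norm less than $\frac1{100}$. Apply the proposition at $(0,y_n)$, with parameters $n,\delta_n$, to the functions $\chi_nb_\theta$, $\theta\in\cT\cap S_n$. We obtain $o_n$, $\rho_n$, and solutions $z_{n,\theta}$ close to $Z_{n,\theta}=Z[0,\chi_nb_\theta]$. We make this choice once for each $n$ and each nonempty subset of $S_n$, and define
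\[
\rho_\cT=\sum_{n\ge1}\rho_n .
\]
The terms have disjoint supports, and the series converges in $C^\infty$ uniformly in $\cT$. Since $\rho_n$ depends only on $\cT\cap S_n$, the map $\cT\mapsto\rho_\cT$ is continuous.

To prove (i) and (ii), choose $\theta^n\in\cT\cap S_n$ for every $n$, and put $b=\sum\chi_nb_{\theta^n}$ for $p>0$. Extend $b$ to $\R$ with $\|b\|_{C^2}\le\frac1{10}$. Then $Z[0,b]=Z_{n,\theta^n}$ on the rulings with $|p-y_n|\le2\delta_n$, and these strips are disjoint. Hence
\[
z=Z[0,b]+\sum_n(z_{n,\theta^n}-Z_{n,\theta^n})
\]
solves (\ref{F}) on $Q$. The series converges in $C^\infty(Q)$, so $z$ is as regular as $b$. If $\alpha$ is a branch, let $\theta^n$ be its longest initial segment in $S_n$. For all $j,l$ we then have
\[
\frac{d^j}{dp^j}\Big(b-\sum_{i\le l}\alpha_ip^{i+3}\Big)=O(p^{l+7/2-j})\qquad\text{as }p\downarrow0 .
\]
Thus $b$ is smooth up to $p=0$. It vanishes there to third order, so a smooth extension, cut off close to $0$, has small $C^2$ norm. This proves (i). If $\theta\in\cT$ has length $l$, take $\theta^n=\theta$ when $\theta\in S_n$, and the empty sequence otherwise. Then $b$ has an extension of class $C^{l+3}$ with small $C^2$ norm, which proves (ii).

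Finally let $z$ be a smooth solution near the origin. It satisfies the hypotheses of (b) on all but finitely many patches. Hence $H_{yy}(0)\ne0$, the function $\mu(y)=(H_{xy}/H_{yy})(0,y)$ is smooth near $0$, and
\begin{equation}
\mu(y_n)=b_{\theta^n}'(y_n)+O(\delta_n)\qquad\text{for some }\theta^n\in\cT\cap S_n.\label{code}
\end{equation}
We claim that for each $l$ the sequences $\theta^n$ eventually begin with a fixed $(\alpha_1,\dots,\alpha_l)$. This is trivial for $l=0$. Assume it for $l$, and put $\mu_l(y)=\mu(y)-\sum_{j\le l}(j+3)\alpha_jy^{j+2}$. By (\ref{code}),
\[
y_n^{-l-3}\mu_l(y_n)=\begin{cases}(l+\frac72)y_n^{-1/2}+o(1)&\text{if $\theta^n$ has length $l$},\\ (l+4)\theta^n_{l+1}+o(1)&\text{otherwise.}\end{cases}
\]
In both cases $\mu_l(y_n)=o(y_n^{l+2})$. Since $\mu_l$ is smooth, its Taylor coefficients through order $l+2$ vanish, and the left side has a finite limit. So for large $n$ the second case holds and the integer $\theta^n_{l+1}$ is constant. This proves the claim, and $\alpha$ is a branch.

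Both theorems are now reduced to the proposition. In \S1 we construct a family $\rho^\lambda$ satisfying (a), which concentrates at a point $o$ as $\lambda\to\infty$. In \S2 we show that any bounded family of solutions obeys high order estimates on both sides of $o$. In \S3 we show that these estimates are violated unless (b) holds.

\section{The Simultaneous Solutions}

Let $B$ be the closed unit disc. Write $H^s_B$ for the functions in $H^s(\R^2)$, possibly vector valued, which are supported in $B$. Let $L_0=\Delta,L_1,\dots,L_N$ be homogeneous second order operators with real constant coefficients, such that no two of their symbols have a common zero in $\mathbb C^2\setminus\{0\}$. Given constants $E_i>0$, define
\begin{equation}
PU=(L_iU_i+E_i\Delta U_0)_{i=1}^N,\qquad U=(U_0,\dots,U_N).\label{P}
\end{equation}
Put $\Lambda_i=\prod_{j\ne i}L_j$, $0\le i\le N$. For every function $\psi$, the vector
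\begin{equation}
U[\psi]=(\Lambda_0\psi,-E_1\Lambda_1\psi,\dots,-E_N\Lambda_N\psi)\label{ker}
\end{equation}
lies in the kernel of $P$.\medskip

\textit{\textbf{Lemma 1.} There is a pseudodifferential operator $R_0$ of order $-2$, mapping $H^s_B$ to $H_B^{s+2}$, such that $PR_0=I-\Pi$. Here $\Pi$ is a smoothing operator of finite rank with range in $C_c^\infty(B_{1/4})$. Moreover, there is $d$ with the following property. If $f$ is smooth, is supported in $B$, and has vanishing moments of order less than $J$, where $J\ge d$, then $f=PU$ with $U$ smooth, supported in $B$, and having vanishing moments of order less than $J-2$.}\medskip

\textit{Proof.} The maximal minors of the symbol of $P$ are nonzero multiples of the symbols of the $\Lambda_i$, whose only common complex zero is the origin. By the Nullstellensatz and Cramer's rule, for some $d$ there are homogeneous constant coefficient operators $Q_\gamma$ of order $d-2$ with $PQ_\gamma=\partial^\gamma I$ for all $|\gamma|=d$.

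Fix $\omega\in C_c^\infty(B_{1/4})$ with integral $1$. We use the Bogovski\u\i\ operators \cite{CM}. These are pseudodifferential operators $\mathcal B_1,\mathcal B_2$ of order $-1$ such that
\[
\partial_1\mathcal B_1f+\partial_2\mathcal B_2f=f-\omega\textstyle\int f,
\]
and $\mathcal B_jf$ is supported in any closed disc containing the supports of $f$ and $\omega$. Iterating $J$ times gives
\[
f=\sum_{|\gamma|<J}c_\gamma(f)\,\partial^\gamma\omega+\sum_{|\gamma|=J}\partial^\gamma\mathcal B_\gamma f,
\]
with $\mathcal B_\gamma$ of order $-J$. Testing with polynomials shows that the $c_\gamma(f)$ are linear combinations of the moments of $f$ of order less than $J$. For the first assertion take $J=d$ and $R_0=\sum Q_\gamma\mathcal B_\gamma$. For the second, write each $\partial^\gamma I$ with $|\gamma|=J$ as $P$ composed with a homogeneous operator of order $J-2$.\qed

We return to the proposition. For small $r>0$ write $(x,y)=q+rw$, $w=(x',y')$. By (\ref{flat}), the principal part at $q$ of the linearization of the system $F(\rho,z_i)=0$, $1\le i\le N$, at $(0,Z_1,\dots,Z_N)$ has the form (\ref{P}) with
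\[
L_i=(\partial_{x'}-m_i\partial_{y'})^2 .
\]
Lemma 1 applies because the $m_i$ are distinct.

We remove the error $\Pi$ by allowing $z_i$ to change along the rulings which leave the patch. For $f$ in the range of $\Pi$, let $u_i$ be the solution of $L_iu_i=f_i$ which vanishes for $x'\le-\frac14$. With $p'=y'+m_ix'$, it vanishes for $|p'|\ge\frac13$, and for $x'\ge\frac14$ it has the form $\alpha_i(p')+x'\beta_i(p')$. The tuples $\tau=(\alpha_i,\beta_i)_{i=1}^N$ so obtained form a finite dimensional space $\mathcal V$. Fix a smooth $\chi(x')$, equal to $0$ for $x'\le0$ and to $1$ for $x'\ge\frac14$. To $\cX=(U,\tau)\in H^{s+2}_B\times\mathcal V$ associate
\begin{equation}
\rho=r^2U_0(w),\qquad z_i=Z_i+\chi(x')(Z_i^\tau-Z_i)+r^2U_i(w),\label{ansatz}
\end{equation}
where
\[
Z_i^\tau=Z\Big[r^2\alpha_i\Big(\frac{p-y_0}r\Big),\ b_i(p)+r\beta_i\Big(\frac{p-y_0}r\Big)\Big].
\]
These functions are defined for $|w|\le2$ when $r,\tau$ are small, and on all of $Q$ when $\tau$ is also small relative to $r$. Let $\cF_r(\cX)=(F(\rho,z_i))_{i=1}^N$, regarded as a function of $w$. Outside $B$ we have $\rho=0$, and $z_i$ agrees locally with $Z_i$ or with $Z_i^\tau$. Hence $\cF_r(\cX)$ is supported in $B$.

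By (\ref{flat}), $r^{-2}(Z_i^\tau-Z_i)$ is smooth in $(w,\tau,r)$ up to $r=0$. Its linearization in $\tau$ at $r=0$, $\tau=0$ is $\alpha_i(p')+x'\beta_i(p')$. So for $s\ge3$ the map $(r,\cX)\mapsto\cF_r(\cX)\in H^s_B$ is smooth near $(0,0)$, we have $\cF_r(0)=0$, and
\[
D\cF_0(0)(U,\tau)=PU+\big(L_i(\chi\cdot(\alpha_i+x'\beta_i))\big)_{i=1}^N .
\]
The function $u_i-\chi\cdot(\alpha_i+x'\beta_i)$ is smooth and supported in $B$. Taking it as $U_i$, with $U_0=0$, we see that every $f$ in the range of $\Pi$ has a smooth preimage. Adding a smoothing operator of finite rank to $R_0$, we obtain a single operator
\[
R:H^s_B\to H_B^{s+2}\times\mathcal V\quad(s\ge0),\qquad D\cF_0(0)R=I .
\]

\textit{\textbf{Lemma 2.} Let $r$ and $\|U\|_{C^2}+|\tau|$ be sufficiently small, and let $\cX=(U,\tau)$.}

\textit{\textup{(1)} If $\cX$ is smooth, then $D\cF_r(\cX)R$ is an isomorphism of $H^s_B$ for every integer $s\ge0$.}

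\textit{\textup{(2)} If $\cF_r(\cX)=0$ and $\cX=\cX_0+Rf$, with $\cX_0$ smooth and $f\in H^3_B$, then $\cX$ is smooth.}\medskip

\textit{Proof.} Write $A\cdot D^2$ for the principal part of $D\cF_r(\cX)$, write $P=A_0\cdot D^2$, and let $R'$ be the first component of $R$. In both cases $A$ is $C^1$ and uniformly close to $A_0$ on $B$, and we extend it to $\R^2$ with these properties. Modulo a smoothing operator,
\[
A\cdot D^2R'=I+(A-A_0)\cdot D^2R' .
\]
The last term has small norm on $L^2(B_2)$. Its commutators with difference quotients are uniformly bounded, since $A\in C^1$ and $[\partial,D^2R']$ has order zero. Taking difference quotients, we conclude that
\begin{equation}
u\in H^0_B,\quad A\cdot D^2R'u\in H^1\quad\Longrightarrow\quad u\in H^1.\label{boot}
\end{equation}

For (2), suppose that $f\in H^s_B$ with $s\ge3$, and apply $\partial^\gamma$, $|\gamma|=s$, to the equation. Since $D^3U\in L^\infty\cap H^{s-1}$, the Gagliardo-Nirenberg inequalities show that all terms other than $A\cdot D^2\partial^\gamma U$ lie in $H^1$. The commutator $[\partial^\gamma,D^2R']$ has order $s-1$. So (\ref{boot}) applies to $\partial^\gamma f$, and $f\in H^{s+1}_B$.

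In (1), the operator is close to the identity on $H^0_B$, and so is invertible there. The same induction, starting at $s=0$, shows that its inverse preserves each $H_B^s$.\qed

Next we create a small disc of negative curvature. Choose $\psi_1,\psi_2\in C_c^\infty(B_1)$, polynomial on $B_{1/2}$, so that $-\Delta\Lambda_0\psi_1=|w|^2$ and $-\Delta\Lambda_0\psi_2=1$ there. For $|t|\le1$ and small $r,\varepsilon$, the implicit function theorem in $H_B^{n+20}$ gives solutions of $\cF_r=0$ of the form
\[
\cX_t=\varepsilon\,(U[\psi_1+t\psi_2],0)+Rf(r,\varepsilon,t).
\]
The function $f$ depends smoothly on the parameters and vanishes for $\varepsilon=0$. By (\ref{ker}), $\partial_\varepsilon f=0$ at $r=\varepsilon=0$. Hence $f$ and $\partial_tf$ are $O(\varepsilon(r+\varepsilon))$. By Lemma 2, $\cX_t$ is smooth. Let $\rho_t$ be given by (\ref{ansatz}), and put $k_t=-\Delta\rho_t$. Then
\[
\varepsilon^{-1}k_t=|w|^2+t+O(r+\varepsilon)\quad\text{in }C^3(B_{1/2}),
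\]
with the same bound for the $t$ derivative of the error. Thus $k_t$ has a unique nondegenerate minimum in this disc, at a point $o_t$. The minimum value increases strictly with $t$, and vanishes at some $t_0$. For $t<t_0$ define $\eta>0$ by $k_t(o_t)=-\varepsilon\eta^2$. Then $\eta\to0$ as $t\uparrow t_0$, and
\begin{equation}
\frac{k_t(o_t+r\eta W)}{\varepsilon\eta^2}=|W|^2-1+O(r+\varepsilon+\eta)\quad\text{in }C^1(\{|W|\le100\}).\label{cavity}
\end{equation}

Let $H_i,E_i$ now denote $H,E$ for the solutions $z_i$ belonging to $\cX_t$. On $B_r(q)$ we have $E_i<2$ and
\begin{equation}
H_i=(m_i,1)\otimes(m_i,1)+O(r+\varepsilon).\label{Hi}
\end{equation}
We fix $r<\delta$ small, and then $\varepsilon$ small depending on $r$. Then $\|\rho_t\|_{C^n}<\delta$, property (a) holds, and $z_i$ satisfies (\ref{menu}) on $B_r(q)$. By (\ref{Hi}), the complex null directions of $H_i$ stay a fixed distance away from those of $H_j$, $j\ne i$, and from those of the identity. The parameter $t<t_0$ will be fixed close to $t_0$ in \S2, and we write $o=o_t$.

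The principal part of $D\cF_r(\cX_t)$ frozen at $o$ is another operator $P^o$ of the form (\ref{P}), with $L_i^o=\cof H_i(o)\cdot D^2$. Lemma 1 applies to it. Set $s=n+20$.\medskip

\textit{\textbf{Lemma 3.} For large $\lambda$ there are smooth solutions $\cX^\lambda$ of $\cF_r=0$, converging to $\cX_t$ in $C^{s-1}$, for which}
\begin{equation}
\rho^\lambda=\rho_t+\sum_{l=0}^s\lambda^{-s-l}\Psi_l(\lambda(\cdot-o))+e^\lambda,\qquad \|e^\lambda\|_{C^{s+4}}\to0 .\label{rho}
\end{equation}
\textit{Here $\Psi_l\in C_c^\infty(\R^2)$. If the Fourier transform of $\Psi_0$ vanishes on a line $\R\xi$, $\xi\neq0$, then $\xi$ annihilates a nonzero null vector of some $H_i(o)$.}\medskip

\textit{Proof.} We work in the variable $w$, in which $o$ corresponds to a point $w_0\in B_{1/2}$. Let $\mathcal L=D\cF_r(\cX_t)(\cdot,0)$. In the variable $\lambda(w-w_0)$, Taylor expansion of the coefficients gives
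\[
\lambda^{-2}\mathcal L\sim P^o+\lambda^{-1}\mathcal L_1+\lambda^{-2}\mathcal L_2+\cdots,
\]
where $\mathcal L_l$ has polynomial coefficients of degree at most $l$. Let $U^0$ be the vector (\ref{ker}) for $P^o$, with $\psi=\Delta^J\omega$. We solve successively
\[
P^oU^l=-\sum_{j=1}^l\mathcal L_jU^{l-j},\qquad 1\le l\le s,
\]
with $U^l$ smooth and supported in $B$. Lemma 1 permits this if $J$ is large, because the moments of $U^0$ of order less than $2J$ vanish, and each step loses at most $s+2$ orders. Put $v=\sum_l\lambda^{-s-l}U^l(\lambda(w-w_0))$. Then $|D^jv|\le C_j\lambda^{j-s}$ and $|D^j\mathcal Lv|\le C_j\lambda^{j+1-2s}$. Including the quadratic terms, we get
\[
|D^j\cF_r(\cX_t+v)|\le C_j\lambda^{j+4-2s}.
\]

Give $H_B^{s+4}$ the norm $\|f\|_\lambda=\sum_{j\le s+4}\lambda^{-j}\|D^jf\|_{L^2}$. This is uniformly equivalent to the sum of its first and last terms, and $\|f_1f_2\|_\lambda\le C\lambda\|f_1\|_\lambda\|f_2\|_\lambda$ by scaling. Let $\widetilde R=R(D\cF_r(\cX_t)R)^{-1}$. By Lemma 2, the operators $D^j\widetilde R$, $j\le2$, are bounded in this norm independently of $\lambda$. Write
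\[
\cF_r(\cX_t+v+\widetilde Rf)=\cF_r(\cX_t+v)+f+\mathcal N(f).
\]
Then $\mathcal N(0)=0$, and $D\mathcal N(f)$ has norm at most $C(\lambda^{2-s}+\lambda\|f\|_\lambda)$ while $\lambda\|f\|_\lambda$ is small. The contraction principle gives a zero with $\|f\|_\lambda\le C\lambda^{4-2s}$. Therefore $\widetilde Rf=O(\lambda^{8-s})$ in $H^{s+6}\subset C^{s+4}$. The solution $\cX^\lambda=\cX_t+v+\widetilde Rf$ is smooth by Lemma 2, and (\ref{rho}) holds.

Up to scaling, $\Psi_0=L_1^o\cdots L_N^o\Delta^J\omega$, and $\widehat\omega(0)\ne0$. If $\widehat\Psi_0$ vanishes on $\R\xi$, it follows that $\cof H_i(o)(\xi,\xi)=0$ for some $i$. This is the last assertion.\qed

For large $\lambda$ the function $\rho^\lambda$ meets all the requirements of the proposition except possibly (b). It remains to prove that (b) holds as well.

\section{The A Priori Estimate}

We first show that $H$ cannot degenerate at $o$.\medskip

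\textit{\textbf{Lemma 4.} There is $c>0$ such that, for $t$ close to $t_0$, every solution of $F(\rho_t,z)=0$ on $B_\delta(q)$ with $\|z\|_{C^7}\le n$ and $E\ge1/n$ satisfies $|H(o_t)|\ge c$.}\medskip

\textit{Proof.} Otherwise compactness gives a $C^6$ solution for $t=t_0$ with $H(o_{t_0})=0$. On a punctured neighborhood of this point $\det H=k_{t_0}E>0$, so $H$ is definite of one sign. The linear part of its Taylor expansion is then both odd and semidefinite of that sign, and hence is zero. Thus $\det H$ vanishes to fourth order, whereas the minimum of $k_{t_0}$ is nondegenerate.\qed

Let $z$ be as in Lemma 4. Then $\det H(o)=O(\eta^2)$, so the two null directions of $H(o)$ make an angle $O(\eta)$. Rotate the variable $W=(X,Y)$ of (\ref{cavity}) so that $\partial_Y$ is an eigenvector of $H(o)$ for the eigenvalue of larger modulus. As a tensor, $H$ is then a nonzero constant times
\begin{equation}
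dY^2+O(\eta)\qquad\text{on }|W|\le100 .\label{cone}
\end{equation}
The constants here are independent of $z$ and $t$. We now fix $t$ so close to $t_0$ that these errors are as small as required below.

Suppose that (b) fails for $\rho^\lambda$ along a sequence $\lambda\to\infty$, and let $z^\lambda$ be solutions for which it fails. After passing to a subsequence, $z^\lambda\to z^\infty$ in $C^7$, where $z^\infty$ is as in Lemma 4. We use the rotation belonging to $z^\infty$. From now on all constants are independent of $\lambda$, and we usually omit the index $\lambda$.

In this section $(x,y)$ denote new coordinates, defined by
\[
X=xe^{-y},\qquad Y=y,\qquad |x|\le4,\ |y|\le3 .
\]
In terms of the components of $H$ in these coordinates, put
\[
m=\frac{H_{xy}}{H_{yy}},\qquad \nu=\frac{\det H}{H_{yy}^2},\qquad T=\partial_x-m\partial_y .
\]
By (\ref{cone}), $H_{yy}\ne0$ and $|m|\le10^{-3}$. The function $\nu$ is a positive multiple of $-\Delta\rho^\lambda$. On the part of the unit circle where $Y\le\frac12$ we have
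\[
\partial_y(X^2+Y^2)=2(Y+Y^2-1)\le-\tfrac12 .
\]
So (\ref{cavity}) shows that, in the region $y\le\frac12$,
\begin{equation}
-\nu_y\ge c-C|\nu|,\qquad\text{and}\qquad \nu\ge c\ \text{ where }|x|\ge3\text{ or }y\le-\tfrac32 .\label{sign}
\end{equation}
For $|y|\le2$ define $\sigma$ by $T\sigma=0$, $\sigma(0,y)=y$. Then $|\sigma-y|\le10^{-2}$, $c\le\sigma_y\le C$, and $\sigma^\lambda\to\sigma^\infty$ in $C^2$. The open set
\[
\Omega=\{|x|<4,\ |y|<2,\ \sigma^\infty<0\}
\]
has $o$ on its boundary. By (\ref{rho}), $\rho^\lambda$ is bounded in $C^{s+4}$ on compact subsets of $\Omega$.\medskip

\textit{\textbf{Lemma 5.} The sequence $z^\lambda$ is bounded in $C^{s+1}$ on compact subsets of $\Omega$.}\medskip

\textit{Proof.} It is bounded in $H^8$. Assuming a bound in $H^j_{\rm loc}(\Omega)$, where $8\le j\le s+2$, we derive one in $H^{j+1}_{\rm loc}(\Omega)$. This suffices, since $H^{s+3}\subset C^{s+1}$.

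Solve the equation in the form $z_{xx}=G(x,y,\nabla z,z_{xy},z_{yy})$. Then $G_{z_{xy}}=2m$ and $G_{z_{yy}}=-(m^2+\nu)$. We claim that the linearization of $z_{xx}-G$ is
\begin{equation}
\mathcal PV=T^2V+(\nu V_y)_y+O(1)\,TV+O(|\nu|)\,V_y .\label{lin}
\end{equation}
Indeed, with $a=\cof H$ we have $H_{yy}\mathcal PV=a^{il}\nabla_i\nabla_lV+O(|\nu|)\nabla V$. The connection is that of $g$ in the case (\ref{DA}), and is Euclidean otherwise. In every case its curvature is $O(|\nu|)$, so the Ricci identity gives $\nabla_ia^{il}=O(|\nu|)$. Thus $H_{yy}\mathcal PV$ equals, up to $O(|\nu|)\nabla V$, the covariant divergence of
\[
a^{il}V_l\,\partial_i=H_{yy}\big((TV)\,T+\nu V_y\,\partial_y\big),
\]
and (\ref{lin}) follows.

Let $V=\partial_y^jz$. Differentiating the equation $j$ times gives
\[
\mathcal PV=j\big(2m_yV_x-(m^2+\nu)_yV_y\big)+\mathcal R=j(2m_yTV-\nu_yV_y)+\mathcal R .
\]
The remainder $\mathcal R$ is a sum of locally bounded coefficients times products of derivatives of $z$, whose orders $i_1,i_2,\dots$ are at most $j$ and satisfy $\sum(i_l-2)_+\le j$. As $j\ge8$, at most one factor has order greater than $j-2$. Since $H^j\subset C^{j-2}$, both $V$ and $\mathcal R$ are bounded in $L^2_{\rm loc}(\Omega)$. We have arrived at
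\begin{equation}
T^2V+(\nu V_y)_y+j\nu_yV_y=O(1)\,TV+O(|\nu|)\,V_y+\mathcal R .\label{V}
\end{equation}

First multiply (\ref{V}) by $\zeta^2\nu_+^2V$, where $0\le\zeta\in C_c^\infty(\Omega)$. Integration by parts gives
\[
\int\zeta^2\big(\nu_+^2(TV)^2+\nu_+^3V_y^2\big)\le C\int\zeta\big(\nu_+|TV|+\nu_+^2|V_y|+|\mathcal R|\big)|V| .
\]
By the Cauchy-Schwarz inequality,
\begin{equation}
\nu_+^3|\nabla V|^2\ \text{ is bounded in }L^1_{\rm loc}(\Omega).\label{ell}
\end{equation}

Next let $\zeta\ge0$ be a smooth function which vanishes near $|x|=4$ and $y=-2$, and equals $1$ near $\{|x|\le3,\ y\ge-\frac32\}$. For $\sigma_0<0$ and $M\ge1$ put
\[
\ell=(\sigma_0-\sigma)_+,\qquad \phi=\zeta\ell^3e^{-M\sigma},\qquad \phi_1=\zeta\sigma_y(M\ell^3+3\ell^2)e^{-M\sigma}\ge cM\phi .
\]
For large $\lambda$ these weights $\phi,\phi_1$ are supported in a fixed compact subset of $\Omega$. Multiply (\ref{V}) by $-\phi V_y$ and integrate by parts, using $[T,\partial_y]=m_y\partial_y$. The result is
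\begin{multline*}
\int-\tfrac12\phi_y\big((TV)^2-\nu V_y^2\big)-(j+\tfrac12)\phi\nu_yV_y^2\\
\le\int|T\phi|\,|TV|\,|V_y|+C\int\phi\big(|TV|+|\nu||V_y|+|\mathcal R|\big)|V_y| .
\end{multline*}
Since $T\sigma=0$, the functions $T\phi$ and $\phi_y+\phi_1$ are supported in the support of $\nabla\zeta$. There $\nu\ge c$, so their contributions are bounded by (\ref{ell}). Using (\ref{sign}) and $-\nu=|\nu|-2\nu_+$, we obtain
\[
\int\big(\tfrac12\phi_1-C\phi\big)\big((TV)^2+|\nu|V_y^2\big)+c\int\phi V_y^2\le\int\phi_1\nu_+V_y^2+C_M,
\]
where $c,C$ are independent of $M$. Fix $M$ so that $\frac12\phi_1-C\phi\ge\phi$. Young's inequality gives
\[
\phi_1\nu_+\le C_M\zeta\ell^2\nu_+\le\tfrac c2\phi+C_M'\nu_+^3 .
\]
We use this on the support of $\phi_1$ and apply (\ref{ell}) again. It follows that $\int\phi|\nabla V|^2$ is bounded.

We may choose $\zeta$ and $\sigma_0$ so that $\phi$ is bounded below on any given compact subset of $\Omega$. Hence $\nabla\partial_y^jz$ is bounded in $L^2_{\rm loc}(\Omega)$. The other derivatives of order $j+1$ are obtained from $z_{xx}=G$, by induction on the number of $x$ derivatives.\qed

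\section{Violation of the Estimate}

Lemma 5 applies equally after the reflection $Y\mapsto-Y$, and gives bounds in a second region $\Omega'$. The boundaries of $\Omega$ and $\Omega'$ are both tangent at $o$ to the $H^\infty(o)$-orthogonal complement of $\partial_Y$, and the two regions lie on opposite sides. We now let $(x,y)$ denote linear coordinates centered at $o$, with the $x$ axis along this common tangent and the $y$ axis along $\partial_Y$. Since $\det H^\infty(o)<0$, we may scale them so that $H^\infty(o)$ is a nonzero multiple of $dy^2-dx^2$. The symbol $\Delta$ continues to denote the original Laplacian. For small $h>0$, consider the trapezoid
\[
D_h=\{|y|\le h,\ |x|\le2(2h-y)\}.
\]
Its base is a compact subset of $\Omega$, and its top is a compact subset of $\Omega'$. On both, the derivatives of $z^\lambda$ through order $s+1$ are bounded by a constant $C_h$.

Near $o$ the null vectors of $H^\lambda$ are $D_\pm=\partial_y+c_\pm\partial_x$, where $c_\pm(o)\to\pm1$ as $\lambda\to\infty$. For small $h$ and large $\lambda$ we have $|c_\pm\mp1|\le\frac12$ on $D_h$. So from every point of $D_h$ both characteristics run down to the base inside $D_h$. Solve the equation for $z_{yy}$, apply $\partial_x^j$, where $8\le j\le s$, and put $W_\pm=D_\mp\partial_x^jz$. Then
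\begin{equation}
D_\pm W_\pm=\Gamma\,\partial_x^j\Delta\rho^\lambda+O(|W_+|+|W_-|)+\mathcal R_j .\label{char}
\end{equation}
Here $\Gamma$ is a nonzero constant times $E/H_{xx}$. The constant in the $O$ term is controlled by the $C^8$ bound, and does not depend on $h$. The remainder $\mathcal R_j$ involves only $\partial_x^i\nabla z$ with $i<j$, and derivatives of $\rho^\lambda$ of order at most $j+1$, those of order $j+1$ appearing linearly.

Let $\mathbf 1_\lambda$ be the indicator function of the disc of radius $C/\lambda$ about $o$. By (\ref{rho}), $\rho^\lambda$ is bounded in $C^s$, and
\[
|D^{s+1}\rho^\lambda|\le C(1+\lambda\mathbf 1_\lambda),\qquad |D^{s+2}\rho^\lambda|\le C(1+\lambda^2\mathbf 1_\lambda).
\]
The integral of $\mathbf 1_\lambda$ along a characteristic is $O(1/\lambda)$. Integrate (\ref{char}) from the base and use Gronwall's inequality. By induction on $j$, we find that $|\partial_x^j\nabla z|\le C_h$ on $D_h$ for $j\le s-1$. For $j=s$ we then have $|\mathcal R_s|\le C_h(1+\lambda\mathbf 1_\lambda)$, and so
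\[
\sup_{D_h}\,(|W_+|+|W_-|)\le C\lambda+C_h,
\]
with $C$ independent of $h$.

Fix $a\in\R$, and integrate (\ref{char}) with $j=s$ along the integral curve of $D_\pm$ through $(a/\lambda,0)$. For large $\lambda$ this curve joins the base of $D_h$ to its top, and $|W_\pm|\le C_h$ at both ends. Hence
\[
\Big|\frac1\lambda\int\Gamma\,\partial_x^s\Delta\rho^\lambda\,dy\Big|\le Ch+\frac{C_h}\lambda .
\]
Let $\lambda\to\infty$, using (\ref{rho}), and then let $h\to0$. Since $\Gamma^\infty(o)\ne0$, we obtain
\[
\int_\R(\partial_x^s\Delta\Psi_0)(a\pm y,y)\,dy=0\qquad\text{for every }a\in\R .
\]
Thus the Fourier transform of $\partial_x^s\Delta\Psi_0$ vanishes on the two lines spanned by $dx\mp dy$. The symbol of $\partial_x^s\Delta$ vanishes on these lines only at the origin, so $\widehat\Psi_0$ vanishes on them too. By Lemma 3, each null direction of $H^\infty(o)$ is a null direction of some $H_i(o)$.

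We can now finish the proof. In the original coordinates, the two null directions of $H^\infty(o)$ make an angle $O(\eta)$. By (\ref{Hi}), null directions belonging to different indices $i$ are a fixed distance apart. With $\eta$ chosen small, both therefore belong to the same $i$, and $H^\infty(o)=c_*H_i(o)$ for some $c_*\ne0$. Since $z^\infty$ and $z_i$ solve the same equation and $\Delta\rho_t(o)\ne0$, comparison of determinants gives $c_*^2=E^\infty(o)/E_i(o)$. So $z^\infty$ and $z_i$ have the same values of $H_{yy}^2/E$ and $H_{xy}/H_{yy}$ at $o$.

The strict inequalities (\ref{menu}) hold for $z_i$. Hence they hold for $z^\infty$, and for $z^\lambda$ when $\lambda$ is large. This contradicts the choice of $z^\lambda$. Therefore $\rho^\lambda$ satisfies (b) for all large $\lambda$. The proposition is proved, and with it Theorems 1 and 2.\qed

\begin{thebibliography}{99}

\bibitem{Co} \textsc{J. Corvino}, \textit{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000), 137--189.

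\bibitem{CM} \textsc{M. Costabel \& A. McIntosh}, \textit{On Bogovski\u\i\ and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. \textbf{265} (2010), 297--320.

\bibitem{Del} \textsc{E. Delay}, \textit{Smooth compactly supported solutions of some underdetermined elliptic PDE, with gluing applications}, Comm. Partial Differential Equations \textbf{37} (2012), 1689--1716.

\bibitem{Den} \textsc{N. Dencker}, \textit{The resolution of the Nirenberg-Treves conjecture}, Ann. of Math. \textbf{163} (2006), 405--444.

\bibitem{FRW} \textsc{M. Foreman, D. Rudolph \& B. Weiss}, \textit{The conjugacy problem in ergodic theory}, Ann. of Math. \textbf{173} (2011), 1529--1586.

\bibitem{HHL} \textsc{Q. Han, J.-X. Hong \& C.-S. Lin}, \textit{Local isometric embedding of surfaces with nonpositive Gaussian curvature}, J. Differential Geom. \textbf{63} (2003), 475--520.

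\bibitem{HK} \textsc{Q. Han \& M. Khuri}, \textit{On the local isometric embedding in $\R^3$ of surfaces with Gaussian curvature of mixed sign}, arXiv:1009.6214.

\bibitem{Ke} \textsc{A. Kechris}, \textit{Classical Descriptive Set Theory}, Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{Kh} \textsc{M. Khuri}, \textit{Counterexamples to the local solvability of Monge-Amp\`ere equations in the plane}, Comm. Partial Differential Equations \textbf{32} (2007), 665--674.

\bibitem{Le} \textsc{H. Lewy}, \textit{An example of a smooth linear partial differential equation without solution}, Ann. of Math. \textbf{66} (1957), 155--158.

\bibitem{L1} \textsc{C.-S. Lin}, \textit{The local isometric embedding in $\R^3$ of 2-dimensional Riemannian manifolds with nonnegative curvature}, J. Differential Geom. \textbf{21} (1985), 213--230.

\bibitem{L2} \textsc{C.-S. Lin}, \textit{The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly}, Comm. Pure Appl. Math. \textbf{39} (1986), 867--887.

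\bibitem{LW} \textsc{Y. Luo \& Q. Wang}, \textit{A smooth metric without local $C^2$ isometric immersions in $\R^3$}, arXiv:2612.41924.

\bibitem{NY} \textsc{N. Nadirashvili \& Y. Yuan}, \textit{Counterexamples for local isometric embedding}, arXiv:math/0208127.

\bibitem{O} \textsc{OpenAI}, \textit{A smooth metric with no local isometric immersion into three-space}, preprint (2026), github.com/openai/math.

\bibitem{Sm} \textsc{K. T. Smith}, \textit{Formulas to represent functions by their derivatives}, Math. Ann. \textbf{188} (1970), 53--77.

\end{thebibliography}

\end{document}
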